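# Modified scattering for all finite-charge solutions of the Maxwell–Dirac–Thirring–Gross–Neveu equations on the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** Selberg proved that the Maxwell–Dirac–Thirring–Gross–Neveu system in one space dimension is globally well posed for spinor data in $L^2$. We determine the long-time behaviour of all these solutions when the mass is positive. Up to an explicit phase, every solution converges strongly in $L^2$ to two profiles moving at the speed of light. No smallness, decay, symmetry or extra regularity is assumed. In particular, there are no solitary waves or breathers. The result is new already for the Maxwell–Dirac equations. The main tool is a nonlinear lower bound on Klein tunnelling that is uniform over null rectangles of all sizes.

## 1. Introduction

Fix $m>0$ and $\alpha,\beta\in\mathbb R$. With $\psi=(u,v)$ and $A_\pm=A_0\pm A_1$, consider

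$$
\begin{aligned}
(\partial_t+\partial_x)u&=-imv+iA_+u+2i\alpha|v|^2u+2i\beta\operatorname{Re}(u\bar v)v,\\
(\partial_t-\partial_x)v&=-imu+iA_-v+2i\alpha|u|^2v+2i\beta\operatorname{Re}(u\bar v)u,\\
\Box A_0&=-|u|^2-|v|^2,\qquad \Box A_1=|u|^2-|v|^2,\qquad \partial_tA_0=\partial_xA_1 .
\end{aligned}\tag{1.1}
$$

Here $\alpha$ and $\beta$ are the Thirring and Gross–Neveu couplings, and $\alpha=\beta=0$ is the Maxwell–Dirac system. Any nonzero electromagnetic coupling can be normalised to $1$ by rescaling the fields. The electric field is $E=\partial_xA_0-\partial_tA_1$.

By *finite-charge data* we mean $\psi_0\in L^2(\mathbb R;\mathbb C^2)$, bounded continuous initial potentials, and an initial electric field $E_0$ with $E_0'=|\psi_0|^2$. The constant $E_0(-\infty)$ is arbitrary.

### Previous results

Global existence for regular data goes back to Chadam [3] and Delgado [6]. Selberg [19] proved global well-posedness of (1.1) for finite-charge data. Selberg and Tesfahun [20] showed that the Maxwell–Dirac system is ill posed below $L^2$.

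Much less is known about asymptotics. Glassey and Chadam [8] showed that solutions of the one-dimensional Maxwell–Dirac system are not asymptotically free and that there are no nontrivial stationary solutions. The massless system can be integrated explicitly (Huh [12]). For $m>0$ I know of no description of the asymptotics, even for small data.

Without the electromagnetic field, Candy and Lindblad [2] proved modified scattering for the Thirring model with small, smooth, decaying data. Large-data asymptotics for that model rely on its complete integrability [17, 9]. Herr, Maulén and Muñoz [11] proved local decay for massless equations and for small odd solutions of certain massive ones, and asked whether Dirac breathers exist.

In three dimensions, modified scattering for Maxwell–Dirac is known for small data [7, 10, 4], and solitary waves exist (see [5]).

### The result

Define

$$
P_\pm(t,y)=\mp2\int_0^tE(t',y\pm t')\,dt',\qquad
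S_\pm(t,y)=\int_0^t\Big[A_\pm(t',y\pm t')+\frac{m^2P_\pm(t',y)}{1+P_\pm(t',y)^2}\Big]dt' .
$$

**Theorem 1.** *For every solution of (1.1) with finite-charge data there are $U,V\in L^2(\mathbb R)$ such that, as $t\to+\infty$,*

$$
\big\|u(t,x)-e^{iS_+(t,x-t)}U(x-t)\big\|_{L^2_x}+\big\|v(t,x)-e^{iS_-(t,x+t)}V(x+t)\big\|_{L^2_x}\longrightarrow0 .
$$

*In particular $\|U\|_2^2+\|V\|_2^2=\|\psi_0\|_2^2$.*

Time reversal gives the corresponding statement as $t\to-\infty$. It follows at once that

$$
\lim_{R\to\infty}\ \limsup_{t\to\infty}\int_{||x|-t|>R}|\psi(t,x)|^2dx=0,
$$

and that, uniformly in $x$,

$$
E(t,x)=E_0(-\infty)+\int_{-\infty}^{x-t}|U|^2+\int_{-\infty}^{x+t}|V|^2+o(1).
$$

Thus all the charge leaves at the speed of light, although the field is massive. No nonzero solution has a charge density that is periodic in time, even up to translation at a speed less than $1$. The Thirring and Gross–Neveu models do have solitary waves, and an arbitrarily weak electromagnetic coupling destroys all of them.

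The proof shows that $E$ has a nonzero limit along almost every ray that carries charge. On these rays the second term in $S_\pm$ is a logarithmic correction. We do not claim a rate of convergence, and we do not characterise the pairs $(U,V)$ that occur.

### Method

The self-generated field can confine charge classically, so escape depends on tunnelling. In a constant field, the Landau–Zener–Sauter transmission probability is $e^{-\pi m^2/|E|}$. Proposition 2 gives a lower bound on transmission for the nonlinear problem, where $E$ is rough and time dependent.

To prove it, we write the equation as an evolution on null lines. The generator is a triangular operator of Livšic type [14]. Similarity of such operators to self-adjoint ones is classical [18, 13, 15], and we derive the formulas we need in §3. From the similarity we build a Lyapunov functional. It combines an interaction weight in the spirit of Glimm and Bony [1] with a Riccati-type correction, as in linear control theory.

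The main new point is that all the errors are controlled, on each null line separately, by $\int|uv|^2$. This works because $u$ is essentially the derivative of $v$ along the line (§4).

## 2. Null coordinates and the tunnelling inequality

Put $s=(t+x)/2$ and $r=(t-x)/2$, so that $\partial_s=\partial_t+\partial_x$ and $\partial_r=\partial_t-\partial_x$. We regard all fields as functions of $(s,r)$ on $\{s+r\ge0\}$.

We use the following facts from [19, Theorems 1 and 2 and their proofs].

- After a $C^1$ gauge transformation the initial potentials vanish. This changes $U$ and $V$ only by unimodular factors.
- The solution is global and conserves $\|\psi(t)\|_2$. It is a limit in $C([0,T];L^2)$ of smooth solutions, and $A_\pm$ and $E$ converge locally uniformly.
- The contraction norms of [19] also give convergence of $u$ in $L^2_rL^\infty_s$ and of $v$ in $L^2_sL^\infty_r$ on compact null rectangles.

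Hence $uv\in L^2_{\rm loc}$, and the equations hold along almost every characteristic. Also $E_0(-\infty)\le E\le E_0(+\infty)$, and

$$
\partial_sE=2|v|^2,\qquad \partial_rE=-2|u|^2,\qquad \partial_sA_-=E=-\partial_rA_+ .\tag{2.1}
$$

Let $\mathcal R=[s_0,s_1]\times[r_0,r_1]$ be a rectangle on which $E\neq0$. Multiply $u$ and $v$ by $\exp(-i\int_{r_0}^rA_-\,dr')$. If $E>0$, also replace $(u,v)$ by $(\bar u,-\bar v)$. The equations become

$$
\partial_su=iAu-imv+N_1,\qquad \partial_rv=-imu+N_2,\qquad \partial_rA=F:=2|E|,\tag{2.2}
$$

with $A$ real. Here $|N_1|\lesssim|u||v|^2$, and $N_2=Bv$ for a real-linear map $B$ with $|B|\lesssim|u|^2$.

**Proposition 2 (tunnelling inequality).** *For each $\Lambda>1$ there are $\delta,C>0$, depending only on $\Lambda,m,\alpha,\beta$, with the following property. If $\Lambda^{-1}<|E|<\Lambda$ on $\mathcal R$ and $\operatorname{osc}_{\mathcal R}E<\delta$, then*

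$$
\operatorname{osc}_{\mathcal R}E+\iint_{\mathcal R}|uv|^2\le C\Big(\int_{r_0}^{r_1}|u(s_1,r)|^2dr+\int_{s_0}^{s_1}|v(s,r_0)|^2ds\Big).\tag{2.3}
$$

*The same holds with $u(s_0,r)$ and $v(s,r_1)$ on the right.*

In words, the flux through the two right-hand sides of a null rectangle controls all the charge passing through it. The second assertion follows from the first by the reflection $x\mapsto-x$. Sections 3–5 prove (2.3).

## 3. The triangular model

In §3 and §4, $J=[0,\ell]$ and $\mu$ is a smooth positive function on $J$. The letters $x,x',y,\rho,\xi$ denote points of $J$. Implicit constants depend only on bounds for $\mu$, $1/\mu$ and the total variation of $\mu$. They do not depend on $\ell$.

On $\mathcal H=L^2(J,\mu\,dy)$ consider

$$
Lf(y)=iyf(y)-\int_0^y\mu f .
$$

Put $\sigma=\pi^{-1}\sinh(\pi\mu)$ and

$$
\Theta_y(\lambda)=\exp\Big(i\int_0^y\frac{\mu(\xi)\,d\xi}{\lambda-\xi}\Big),\qquad
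\theta_y(x)=\mathrm{p.v.}\int_0^y\frac{\mu(\xi)\,d\xi}{x-\xi}.
$$

Off $[0,y]$ we have $|\Theta_y^{\pm1}|\le e^{\pi\sup\mu}$. For $0<x<y$, the boundary values are $\Theta_y(x\pm i0)=e^{\pm\pi\mu(x)}e^{i\theta_y(x)}$. Let $d\mu$ denote the measure $\mu'(\xi)\,d\xi+\mu(0)\delta_0$. Then

$$
\theta_y(x)=\int_{[0,y]}\log|x-\xi|\,d\mu(\xi)-\mu(y)\log|x-y| .\tag{3.1}
$$

For smooth $f$ define

$$
Wf(x)=f(0)+\int_0^xf'(y)e^{-i\theta_y(x)}dy,\qquad
C_\rho(\lambda)=\Theta_\rho(\lambda)\int_0^\rho\frac{\mu(y)f(y)}{\Theta_y(\lambda)(\lambda-y)}\,dy .
$$

Finally, let

$$
Hg(x)=\mathrm{p.v.}\int_J\frac{g(x')\,dx'}{x-x'},\qquad \Gamma=\pi\coth(\pi\mu)+iH .
$$

Since $\|H\|\le\pi$, the operator $\Gamma$ is self-adjoint on $L^2(J,dx)$ and satisfies $1\lesssim\Gamma\lesssim1$.

**Lemma 3.** *$W$ extends to an isomorphism of $\mathcal H$ with $\|W^{\pm1}\|\lesssim1$, and*

$$
WL=ixW,\qquad WW^*=\Gamma\mu .\tag{3.2}
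$$

*With $w=Wf$,*

$$
C_\rho(\lambda)=\int_0^\rho\frac{\sigma(x)e^{i\theta_\rho(x)}w(x)}{\lambda-x}\,dx .\tag{3.3}
$$

*Away from the support of the input, $W$, $W^*$ and $W^{-1}$ have kernels $a(x,x')/(x-x')$ with respect to $dx'$, where $a$ is respectively*

$$
i\mu(x')e^{-i\theta_{x'}(x)}1_{x'<x},\qquad i\mu(x')e^{i\theta_x(x')}1_{x'>x},\qquad -i\sigma(x')e^{i\theta_x(x')}1_{x'<x}.\tag{3.4}
$$

*Proof.* Let $f$ be smooth. We have $\partial_y\Theta_y^{-1}=-i\mu\Theta_y^{-1}/(\lambda-y)$. Integration by parts therefore gives $WLf=ixWf$ and

$$
C_\rho=if(\rho)-i\Theta_\rho\Big(f(0)+\int_0^\rho f'(y)\Theta_y^{-1}dy\Big).\tag{3.5}
$$

So $C_\rho$ is bounded and holomorphic off $[0,\rho]$, and it vanishes at infinity. Such a function is the Cauchy integral of its jump.

Fix $x\in(0,\rho)$. For $y>x$ the function $\Theta_\rho/\Theta_y$ has no jump at $x$, and for $y<x$ the function $\Theta_y$ has none. The jump of $C_\rho$ is therefore $-2\pi i\sigma e^{i\theta_\rho}w$. This proves (3.3).

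In the same way, $G:=C_\ell/\Theta_\ell=\int_Jg(x)(\lambda-x)^{-1}dx$ for a bounded function $g$, and $G(x\pm i0)=Hg\mp i\pi g$. Computing the jump of $\Theta_\ell G$ gives $w=\Gamma g$.

The function $\Theta_yG-C_y$ is bounded and holomorphic off $[y,\ell]$, with jump $-2\pi ie^{i\theta_y}g$. Comparing coefficients of $1/\lambda$ at infinity gives

$$
\int_y^\ell\mu f=\int_y^\ell e^{i\theta_y(x)}g(x)\,dx .
$$

Multiply by $\overline{f'(y)}$, integrate in $y$, and add $\overline{f(0)}$ times the identity for $y=0$. The result is

$$
\|f\|_{\mathcal H}^2=\int_Jg\bar w\,dx=\int_J(\Gamma^{-1}w)\bar w\,dx .
$$

Hence $\|Wf\|\approx\|f\|$. Since $W1=1$ and $WL=ixW$, the range of $W$ contains all polynomials. So $W$ is invertible, and the last identity says that $WW^*=\Gamma\mu$.

The kernel of $W$ follows by integration by parts, and that of $W^*$ by duality. Letting $\lambda\to\infty$ in (3.3) gives $\int_0^\rho\mu f=\int_0^\rho\sigma e^{i\theta_\rho}w$, which extends to all $f\in\mathcal H$. Differentiating in $\rho$ away from the support of $w$ gives the kernel of $W^{-1}$. ∎

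## 4. Estimates on one null line

### 4.1. Dyadic norms

For an interval $Z$ define

$$
\|\varphi\|_{\mathcal M(Z)}=\sup_Z|\varphi|+\sup_{d>0}d^{-3/4}\|\varphi(\cdot+d)-\varphi\|_{L^{4/3}(Z\cap(Z-d))}.
$$

This norm is scale invariant and submultiplicative. It is bounded by a constant times $\|\varphi\|_{BV(Z)}:=\sup_Z|\varphi|+\operatorname{Var}_Z\varphi$.

We have $\big\|\log|\cdot+d|-\log|\cdot|\big\|_{L^{4/3}(\mathbb R)}=Cd^{3/4}$. By (3.1), it follows that $\|e^{\pm i\theta_y}\|_{\mathcal M(J)}\lesssim1$ for every $y$. Using also $|\partial_{x'}\theta_{x'}(x)|\lesssim|x-x'|^{-1}$, we see that each function in (3.4) satisfies $\|a(x,\cdot)\|_{\mathcal M(J)}\lesssim1$.

Call an operator *admissible* if its $L^2$ norm is $\lesssim1$ and its off-support kernel is $a(x,x')/(x-x')$ with $\sup_x\|a(x,\cdot)\|_{\mathcal M(J)}\lesssim1$. Thus $W$, $W^*$ and $W^{-1}$ are admissible.

Let $\mathcal D$ be the set of dyadic subintervals of $J$, and $\mathcal D_j(Z)$ the set of $j$-th generation descendants of $Z$. For $f\in L^2(J)$ and $I,Z\in\mathcal D$ put

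$$
\|f\|_Y^4=\sum_{Z\in\mathcal D}\frac1{|Z|}\Big|\int_Zf\Big|^4,\qquad
n_Z(f)=\sum_{j\ge0}2^{j/8}\Big(\sum_{Z'\in\mathcal D_j(Z)}\Big|\int_{Z'}f\Big|^4\Big)^{1/4},
$$

$$
T_I(f)=\sum_{k\ge0}2^{-3k/4}\sum_{|Z|=2^k|I|,\ \operatorname{dist}(Z,I)\le4|Z|}n_Z(f).
$$

Note that $\|f\|_Y\lesssim\ell^{1/4}\|f\|_2$. We use this only for density arguments. We need four elementary facts.

**Pairing.** We have

$$
\Big|\int_Zf\varphi\Big|\lesssim n_Z(f)\Big(\frac1{|Z|}\int_Z|\varphi|\Big)^{1/8}\|\varphi\|_{\mathcal M(Z)}^{7/8}\le n_Z(f)\|\varphi\|_{\mathcal M(Z)} .\tag{4.1}
$$

To see this, normalise $\|\varphi\|_{\mathcal M(Z)}=1$ and let $a$ be the mean of $|\varphi|$. Expand $\varphi$ in dyadic martingale differences. The values of the $j$-th difference on the intervals of $\mathcal D_j(Z)$ have $\ell^{4/3}$ norm $\lesssim\min(1,(2^ja)^{3/4})\le(2^ja)^{1/8}$. Now apply Hölder's inequality.

**Summation.** We have

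$$
\sum_{I\in\mathcal D}\frac{T_I(f)^4}{|I|}\lesssim\sum_{Z\in\mathcal D}\frac{n_Z(f)^4}{|Z|}\lesssim\|f\|_Y^4 .\tag{4.2}
$$

Both bounds follow from Minkowski's inequality. For the first, each $Z$ occurs at level $k$ for $O(2^k)$ intervals $I$, which leads to the series $\sum2^{-3k/4}2^{k/2}$. The second leads to $\sum2^{j/8}2^{-j/4}$.

**Endpoints.** Let $I_j^\pm$ be the leftmost and rightmost members of $\mathcal D_j(I)$. Minkowski's inequality also shows that

$$
|c_I|\lesssim\sum_{j\ge0}(d_{I_j^-}+d_{I_j^+})\ \text{ for all }I\quad\Longrightarrow\quad\sum_I\frac{|c_I|^4}{|I|}\lesssim\sum_Z\frac{d_Z^4}{|Z|}.\tag{4.3}
$$

**Tails.** Write $I^*=3I\cap J$. By considering the sets $\hat I^*$ for the successive ancestors $\hat I$ of $I$, we partition $J\setminus I^*$ into dyadic *tail intervals* $Z$. There are at most three of each length $2^k|I|$, $k\ge0$, and they satisfy $|Z|\le\operatorname{dist}(Z,I)\le4|Z|$. By (4.1), every admissible operator $\mathcal T$ obeys

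$$
|\mathcal T(f1_{J\setminus I^*})|\lesssim T_I(f)/|I|\quad\text{on }I.\tag{4.4}
$$

**Lemma 4.** *The operators $W$ and $W^*$ have norm $\lesssim1$ on $Y$. Multiplication by $\varphi$ has norm $\lesssim\|\varphi\|_{\mathcal M(J)}$ on $Y$.*

*Proof.* The statement about multiplication follows from (4.1) and (4.2).

We have $W1_{[y,\ell]}=e^{-i\theta_y}1_{[y,\ell]}$, so $\|W1_I\|_{\mathcal M(J)}\lesssim1$. Use duality and (4.1) for $f1_{I^*}$, and (4.4) for the rest of $f$. This gives $|\int_I\mu W^*f|\lesssim T_I(f)$. By (4.2), $W^*$ is bounded on $Y$.

For $W$ we may take $f$ smooth. If $\operatorname{Re}\lambda\in\overline Z$ and $|\operatorname{Im}\lambda|\approx|Z|$, the definition of $C_\ell$ and (4.1) give $|C_\ell(\lambda)|\lesssim T_Z(f)/|Z|$. By (3.3) and Cauchy's theorem in each half-plane, $2\pi i\int_I\sigma e^{i\theta_\ell}Wf$ is the integral of $C_\ell$ around the rectangle $I+i[-|I|,|I|]$. Therefore

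$$
\Big|\int_I\sigma e^{i\theta_\ell}Wf\Big|\lesssim\sum_{j\ge0}\big(T_{I_j^-}(f)+T_{I_j^+}(f)\big).
$$

Apply (4.3) and (4.2), and then multiply by $\sigma^{-1}e^{-i\theta_\ell}$. ∎

### 4.2. A weight adapted to the solution

Fix $z\in C^1(J;\mathbb C)$ and define

$$
\kappa=\|zz'\|_2^{1/2},\qquad \|f\|_X=\|zf\|_2+\kappa\|f\|_Y .
$$

All constants below are independent of $z$. Let $M$ be the uncentred Hardy–Littlewood maximal function of $|zz'|1_J$, so that $\|M\|_2\lesssim\kappa^2$.

Call $I\in\mathcal D$ *good* if $z$ does not vanish on $9I\cap J$ and

$$
\int_{9I\cap J}|z'|\le\min_{9I\cap J}|z| .
$$

Let $\mathcal W$ be the family of maximal good intervals, and put $z_I=\max_I|z|$. These intervals partition $\{z\neq0\}$ up to a null set, and $|z|\approx z_I$ on $I^*$.

The sets $I^*$, $I\in\mathcal W$, have bounded overlap. Indeed, if $3I$ met $3I'$ with $|I'|\le|I|/8$, the parent of $I'$ would be good.

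If $\mathcal W=\{J\}$, there are no tail intervals, and all terms containing $T_I$ below are to be omitted. Otherwise the parent $\hat I$ of each $I\in\mathcal W$ is not good. Considering separately the cases where $|z|$ does or does not stay above $z_I/2$ on $9\hat I\cap J$, we find

$$
z_I^2\lesssim\int_{9\hat I\cap J}|zz'|\lesssim|I|\inf_IM .
$$

Hence $\sum_{I\in\mathcal W}z_I^4/|I|\lesssim\kappa^4$. Bounded overlap, the Cauchy–Schwarz inequality and (4.2) now give

$$
\sum_{I\in\mathcal W}z_I^2\|f\|_{L^2(I^*)}^2\lesssim\|zf\|_2^2,\qquad
\sum_{I\in\mathcal W}z_I^2\frac{T_I(f)^2}{|I|}\lesssim\kappa^2\|f\|_Y^2 .\tag{4.5}
$$

**Lemma 5.** *(a) $\|z'\|_Y\lesssim\kappa$.*

*(b) Lemma 4 holds with $X$ in place of $Y$.*

Part (a) is a variant of Mironescu's theorem on fractional powers of Sobolev functions [16].

*Proof.* (a) Suppose $|z(x)|\ge|z(x')|$ and put $d=|z(x)-z(x')|\le2|z(x)|$. Between $x$ and $x'$, the curve $z$ travels a distance at least $d/4$ within the region $|z|\ge|z(x)|/2$. So $d\,|z(x)|\lesssim|x-x'|M(x)$. By symmetry,

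$$
\iint_{J\times J}\frac{|z(x)-z(x')|^4}{|x-x'|^3}\lesssim\int_J\int_0^\infty\min\Big(|z(x)|,\frac{\eta M(x)}{|z(x)|}\Big)^4\frac{d\eta}{\eta^3}\,dx\lesssim\int_JM^2\lesssim\kappa^4 .
$$

Let $d_Z=|Z|^{-2}\iint_{Z\times Z}|z(x)-z(x')|$. By Jensen's inequality and the last estimate, $\sum d_Z^4/|Z|\lesssim\kappa^4$. Telescoping the averages of $z$ towards the endpoints of $I$ verifies the hypothesis of (4.3) for $c_I=\int_Iz'$.

(b) For admissible $\mathcal T$, (4.4) gives $\|\mathcal Tf\|_{L^2(I)}\lesssim\|f\|_{L^2(I^*)}+|I|^{-1/2}T_I(f)$. By (4.5), $\|z\mathcal Tf\|_2\lesssim\|f\|_X$. Combine this with Lemma 4. ∎

For the rest of §4, let $h$ be a function with $1\le h\le2$ and $\operatorname{Var}h\le1$, and put

$$
Q=W^*hW .
$$

**Lemma 6 (coercivity).** *For every $\varepsilon>0$,*

$$
\|zf\|_2\le\varepsilon\kappa\|f\|_Y+C_\varepsilon\big(\|zWf\|_2+\|zWQf\|_2\big).
$$

*Proof.* Put $g=\mu hWf$. Then $f=\mathcal Tg$, where $\mathcal T=W^{-1}(\mu h)^{-1}$ is admissible. Also $\|g\|_Y\lesssim\|f\|_Y$. By (3.2), $WQf=\Gamma g$, so that pointwise

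$$
|g|+|Hg|\lesssim|Wf|+|WQf| .
$$

Fix $I\in\mathcal W$ and put $g_1=g1_{J\setminus I^*}$. By (4.5), it suffices to show that for $x\in I$

$$
|I|\,|\mathcal Tg_1(x)|\lesssim\varepsilon T_I(g)+C_\varepsilon|I|^{1/2}\big(\|g\|_{L^2(I^*)}+\|Hg\|_{L^2(I)}\big).\tag{4.6}
$$

We use a Runge-type approximation. Rescale so that $I=[-\frac12,\frac12]$, and write $\mathcal Tg_1(x)=\int g_1\varphi$ with $\varphi$ supported in $J\setminus I^*$.

First remove from $\varphi$ the tail intervals longer than $2^{k_0}$. By (4.1) this costs $O(2^{-k_0/4})T_I(g)$. What remains is bounded in $\mathcal M(\mathbb R)$. Mollify it at scale $\eta$. The change is $O(\eta^{3/4})$ in $L^{4/3}$ and bounded in $\mathcal M(\mathbb R)$, so by (4.1) it costs at most $C_{k_0}\eta^{3/32}T_I(g)$. Choose $k_0$ and then $\eta$ so that both costs are at most $\varepsilon T_I(g)$.

Now view the mollified function as a function of $\zeta=1/x'\in[-\frac23,\frac23]$. It vanishes near $0$ and has $C^2$ norm at most $C_\varepsilon$. It can therefore be approximated within $\varepsilon$ in $C^1$ by a polynomial $p(\zeta)$ with $p(0)=0$, whose degree and coefficients are bounded in terms of $\varepsilon$. On each tail interval $Z$ the error has $BV$ norm $\lesssim\varepsilon/|Z|$. It costs $O(\varepsilon)T_I(g)$.

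It remains to bound finitely many moments $\int g_1(x')(x')^{-n}dx'$ with $n\ge1$. Up to sign, these are Taylor coefficients at $0$ of

$$
\Xi(\lambda)=\int\frac{g_1(x')\,dx'}{\lambda-x'} .
$$

By (4.1), $|\Xi|\lesssim T_I(g)$ in the unit disc. Montel's theorem and the identity theorem give, for every $n$ and every $\varepsilon'>0$,

$$
|\Xi^{(n)}(0)|\le\varepsilon'\sup_{|\lambda|<1}|\Xi|+C_{n,\varepsilon'}\|\Xi\|_{L^2(I)} .
$$

On $I$ we have $\Xi=Hg-H(g1_{I^*})$. Taking $\varepsilon'$ small in terms of $\varepsilon$ proves (4.6). ∎

The next form will appear as the derivative of $Q$. For real $b$ and $\varepsilon>0$ put

$$
\mathcal B_\varepsilon(b;w)=\operatorname{Im}\iiint_{x'<\rho<x-\varepsilon}b(\rho)\,h(x)\mu(x)\sigma(x')\,e^{i(\theta_\rho(x')-\theta_\rho(x))}\frac{\overline{w(x)}\,w(x')}{(x-x')^2}\,dx'\,d\rho\,dx .
$$

**Lemma 7.** *The following hold uniformly in $\varepsilon$.*

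*(a) $|\mathcal B_\varepsilon(b;w)|\lesssim\|b\|_{BV}\|w\|_2^2$.*

*(b) If $b$ vanishes where $z$ does, and $\|b1_I\|_{BV(J)}\lesssim z_I^2$ for all $I\in\mathcal W$, then $|\mathcal B_\varepsilon(b;w)|\lesssim\|w\|_X^2$.*

*Proof.* (a) Normalise $\|b\|_{BV}=1$. The measure $\nu=|d\mu|+|dh|+|db|$ has mass $\lesssim1$. The kernels

$$
k_\xi(x,x')=\frac{1_{x'\le\xi\le x}+\big|\log|x-\xi|-\log|x'-\xi|\big|}{|x-x'|}
$$

are bounded on $L^2$ uniformly in $\xi$, by Schur's test with the weight $|x-\xi|^{-1/2}$. The kernel $\varepsilon(x-x')^{-2}1_{x-x'>\varepsilon}$ is also uniformly bounded on $L^2$. We may therefore discard kernels dominated by this one or by $\int k_\xi\,d\nu(\xi)$.

By (3.1),

$$
\theta_\rho(x')-\theta_\rho(x)=\mu(\rho)\log\frac{x-\rho}{\rho-x'}+\int_{[0,\rho]}\log\frac{|x'-\xi|}{|x-\xi|}\,d\mu(\xi).
$$

Carry out the $\rho$-integration. Up to discarded kernels, we may drop the last integral from the phase, replace $b(\rho)$, $\mu(\rho)$, $h(x)$, $\mu(x)$ by their values at $x'$, and extend the range of $\rho$ up to $x$. Euler's beta integral gives

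$$
\int_0^1\Big(\frac{1-\eta}{\eta}\Big)^{i\mu}d\eta=\frac{\pi\mu}{\sinh\pi\mu},
$$

which is real. We are left with

$$
\operatorname{Im}\iint_{x-x'>\varepsilon}c(x')\frac{\overline{w(x)}\,w(x')}{x-x'}\,dx'\,dx,\qquad c=bh\mu^2\ \text{ real}.
$$

Write out the imaginary part and exchange $x$ and $x'$ in the conjugate term. Replacing $c(x)$ by $c(x')$ there produces another discarded kernel. The expression becomes $1/(2i)$ times the same integral over $|x-x'|>\varepsilon$. This is a truncated Hilbert transform, which is uniformly bounded on $L^2$.

(b) We have $\mathcal B_\varepsilon(b;w)=\sum_{I\in\mathcal W}\mathcal B_\varepsilon(b1_I;w)$. By (4.5), it suffices to prove

$$
|\mathcal B_\varepsilon(b1_I;w)|\lesssim z_I^2\big(\|w\|_{L^2(I^*)}^2+|I|^{-1}T_I(w)^2\big).
$$

The part with $x,x'\in I^*$ is covered by (a).

Suppose exactly one of $x,x'$ lies outside $I^*$, and integrate in that variable first. Since $x'<\rho<x$ and $\rho\in I$, the kernel without the factor $b$ has $\mathcal M(Z)$ norm $\lesssim|Z|^{-2}$ on each tail interval $Z$. By (4.1), this part is

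$$
\lesssim z_I^2|I|\cdot\|w\|_{L^1(I^*)}|I|^{-2}T_I(w)\lesssim z_I^2\|w\|_{L^2(I^*)}|I|^{-1/2}T_I(w).
$$

If both variables lie outside $I^*$, use

$$
(x-x')^{-2}=\int_0^\infty\eta\,e^{-\eta(x-\rho)}e^{-\eta(\rho-x')}d\eta .
$$

For fixed $\rho$ and $\eta$ the integrals in $x$ and $x'$ separate. By (4.1), each of them is

$$
\lesssim\sum_{Z\ \rm tail}e^{-\eta|Z|}n_Z(w)\lesssim(\eta|I|)^{-3/4}e^{-\eta|I|/2}\,T_I(w).
$$

Integrating in $\eta$ and over $\rho\in I$ gives $O(z_I^2|I|^{-1}T_I(w)^2)$. ∎

## 5. Proof of the tunnelling inequality

The hypotheses of Proposition 2 are strict inequalities, so by approximation we may assume that the solution is smooth. We use the form (2.2).

We shall choose a small $\tau$, then a large $K$, and finally $\delta=\min(\tau^2,K^{-1})$. Implicit constants depend only on $\Lambda,m,\alpha,\beta$, and not on $\tau$ or $K$. Unlabelled norms and inner products are those of $L^2([r_0,r_1],dr)$. A dot denotes $\partial_s$ at fixed $r$.

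**Step 1: the equation on a null line.** Put $\mathcal Vf(r)=\int_{r_0}^rf$ and $v_0(s)=v(s,r_0)$. Solving for $v$ in (2.2) gives

$$
\dot u=Lu-imv_0-im\mathcal VN_2+N_1,\qquad L=iA-m^2\mathcal V .\tag{5.1}
$$

For fixed $s$, use the coordinate $y=A(s,r)-A(s,r_0)$ and put $\mu=m^2/F$. Then $m^2dr=\mu\,dy$, and $L$ is the operator of §3 plus the constant $iA(s,r_0)$. The function $\mu$ is monotone and $\mu\approx1$. We obtain operators $W=W(s)$ on $L^2(dr)$ with $WL=iAW$.

Define

$$
e=E-\min_{\mathcal R}E\in[0,\delta],\qquad h=1+Ke,\qquad Q=W^*hW .
$$

Then $1\lesssim Q\lesssim1$, and

$$
\operatorname{Re}\langle Lf,Qf\rangle=\operatorname{Re}\langle iAWf,hWf\rangle=0\quad\text{for all }f.\tag{5.2}
$$

**Step 2: the weight.** Let $\Psi$ be the real-linear map solving $\partial_r\Psi=B\Psi$ with $\Psi(r_0)=\mathrm{Id}$. Since $\|u\|^2\le\delta$, both $\Psi$ and $\Psi^{-1}$ have $BV$ norm $\lesssim1$.

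Put $z=\Psi^{-1}v$. Then $u=(iF/m)\Psi\,\partial_yz$, so $|z|\approx|v|$ and $|\partial_yz|\approx|u|$. Use this $z$ in §4.2. The $Y$ norm is invariant under complex conjugation, so Lemmas 4 and 5(a) give

$$
\kappa^2\approx\|uv\|,\qquad\|u\|_Y\lesssim\kappa,\qquad\|u\|_X\lesssim\kappa^2 .\tag{5.3}
$$

Apply Lemma 6 with $f=u$ and a small fixed $\varepsilon$. Absorbing the first term on the right, we get

$$
\kappa^2\lesssim\|vWu\|+\|vWQu\| .\tag{5.4}
$$

**Step 3: the derivative of $Q$.** We claim that

$$
\big|\langle\dot Qf,f\rangle-2K\|vWf\|^2\big|\lesssim\|f\|_X^2 .\tag{5.5}
$$

Let $f$ be a fixed smooth function of $r$. Put $w=Wf$ and $b=\dot F/F=\pm4|v|^2/F$. We differentiate at fixed $r$ and express the result in the coordinate $y$.

Write $\gamma_y(x)=\int_0^y\mu(\xi)(x-\xi)^{-2}d\xi$ for $y<x$. The measure $\mu\,d\xi=m^2dr$ does not depend on $s$, while the derivative of $x-\xi$ is $\int_\xi^xb$. Hence

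$$
\dot\theta_y(x)=-\int_0^xb(\rho)\gamma_{\min(y,\rho)}(x)\,d\rho .
$$

This has only a logarithmic singularity at $y=x$, so we may differentiate under the integral defining $W$:

$$
\dot Wf(x)=\int_0^xb(\rho)D_\rho(x)\,d\rho,\qquad D_\rho(x)=i\int_0^xf'(y)e^{-i\theta_y(x)}\gamma_{\min(y,\rho)}(x)\,dy .
$$

The function $D_\rho(x)$ likewise has at most a logarithmic singularity at $\rho=x$.

Differentiate (3.5) at $\lambda=x>\rho$, using $\partial_x\theta_y(x)=-\gamma_y(x)$. This gives

$$
D_\rho(x)=i\gamma_\rho(x)w(x)+ie^{-i\theta_\rho(x)}C_\rho'(x).
$$

The first term does not contribute to $\operatorname{Re}(\bar wD_\rho)$. Inserting (3.3) in the second, we obtain by dominated convergence

$$
m^2\operatorname{Re}\langle\dot Wf,hw\rangle=\lim_{\varepsilon\to0}\mathcal B_\varepsilon(b;w).
$$

The function $b=\pm4|\Psi z|^2/F$ satisfies the hypothesis of Lemma 7(b). Moreover $\|w\|_X\lesssim\|f\|_X$ and $\dot h=2K|v|^2$. This proves (5.5) for smooth $f$.

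By Lemma 7(a), we also have $|\langle\dot Qf,f\rangle|\le C_0\|f\|^2$, where $C_0$ depends on the smooth solution. By density and polarisation, $Q(s)$ is Lipschitz in operator norm and weakly differentiable, and (5.5) holds for all $f\in L^2$. Together with the resolvent identity, this justifies the differentiation in the next step.

**Step 4: the Lyapunov functionals.** For $j=1,2$ define

$$
\omega_j=j\tau-e,\qquad\Pi_j=(Q^{-1}-\omega_j)^{-1},\qquad u_j=(1-\omega_jQ)^{-1}u,\qquad q_j=\Pi_ju=Qu_j .
$$

For small $\tau$, the operator $\Pi_j$ is self-adjoint and $1\lesssim\Pi_j\lesssim1$. We have $\|\omega_j\|_{BV}\lesssim\tau$ and $\|e\|_{BV}\lesssim\tau^2$. The Neumann series, Lemma 5(b) and (5.3) give

$$
\|u_j\|_X+\|q_j\|_X\lesssim\kappa^2,\qquad\|u_j-u-j\tau Qu\|_X\lesssim\tau^2\kappa^2 .\tag{5.6}
$$

Since $\dot\omega_j=-2|v|^2$,

$$
\frac d{ds}\langle\Pi_ju,u\rangle=\langle\dot Qu_j,u_j\rangle-2\|vq_j\|^2+2\operatorname{Re}\langle\dot u,q_j\rangle .\tag{5.7}
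$$

Put $\zeta_j(r)=\int_r^{r_1}q_j$. We have $u=u_j-\omega_jq_j$ and $\partial_r\omega_j=2|u|^2$. By (5.2),

$$
\begin{aligned}
2\operatorname{Re}\langle Lu,q_j\rangle&=2m^2\operatorname{Re}\langle\mathcal V\omega_jq_j,q_j\rangle=-m^2\int\omega_j\,\partial_r|\zeta_j|^2dr\\
&=m^2\omega_j(r_0)|\zeta_j(r_0)|^2+2m^2\|u\zeta_j\|^2 .
\end{aligned}
$$

The other terms of (5.1) contribute to $2\operatorname{Re}\langle\dot u,q_j\rangle$ at most

$$
2m|v_0||\zeta_j(r_0)|+C\|uv\|\|u\zeta_j\|+C\|uv\|\|vq_j\|
$$

in absolute value. Since $\omega_j(r_0)\ge\tau/2$, Young's inequality absorbs the terms containing $\zeta_j$. With (5.5)–(5.7) we obtain

$$
\frac d{ds}\langle\Pi_ju,u\rangle\ge2K\|vWu_j\|^2-C\kappa^4-2\tau^{-1}|v_0|^2 .\tag{5.8}
$$

**Step 5: conclusion.** By (5.6), $u=2u_1-u_2$ and $\tau Qu=u_2-u_1$, up to errors $O(\tau^2\kappa^2)$ in $X$. So (5.4) gives

$$
\kappa^2\lesssim\tau^{-1}\big(\|vWu_1\|+\|vWu_2\|\big)+\tau\kappa^2 .
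$$

Fix $\tau$ small enough to absorb the last term. Then fix $K$ so large that the sum of (5.8) over $j=1,2$ yields

$$
\frac d{ds}\langle(\Pi_1+\Pi_2)u,u\rangle\ge\|uv\|^2-4\tau^{-1}|v_0|^2 .
$$

Integration over $[s_0,s_1]$ bounds $\|u(s_0)\|^2+\iint_{\mathcal R}|uv|^2$ by the right side of (2.3). Finally, (2.1) gives

$$
\operatorname{osc}_{\mathcal R}E=E(s_1,r_0)-E(s_0,r_1)=2\|u(s_0)\|^2+2\int_{s_0}^{s_1}|v_0|^2ds .
$$

This proves Proposition 2. ∎

## 6. The electric field at infinity

By (2.1), the bounded function $E$ is nondecreasing in $s$ and nonincreasing in $r$. Hence the limits

$$
E^R(r)=\lim_{s\to\infty}E(s,r),\qquad E^L(s)=\lim_{r\to\infty}E(s,r)
$$

exist and are monotone. Comparison with $t=0$ shows that $E^R(-\infty)=E_0(+\infty)$ and $E^L(-\infty)=E_0(-\infty)$.

The next proposition says that no charge concentrates on a light ray and that none stays behind.

**Proposition 8.** *The functions $E^R$ and $E^L$ are continuous, and $E^R(+\infty)=E^L(+\infty)$.*

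*Proof.* Fix $r_*\in\mathbb R\cup\{+\infty\}$, with the convention $E(s,+\infty)=E^L(s)$. Put

$$
a=\lim_{s\to\infty}E(s,r_*),\qquad c=\lim_{r\uparrow r_*}E^R(r).
$$

Then $a\le c$. Suppose $a<c$. At least one of $a,c$ is nonzero. Fix $d\in(0,c-a)$ so small that Proposition 2 applies, with fixed constants, whenever $E$ stays within $d$ of that nonzero value. Let $0<\varepsilon\ll d$.

*Case $c\neq0$.* Choose successively:

- $r_0<r_*$ with $E^R(r_0)<c+\varepsilon$;
- a large $s_0$ with $E(s_0,r_0)>c-\varepsilon$;
- $r_1\in(r_0,r_*)$ with $E(s_0,r_1)=c-d$, which is possible because $E(s_0,r_*)\le a$;
- $s_1>s_0$ with $E(s_1,r_1)>c-\varepsilon$.

On the resulting rectangle, $c-d\le E\le c+\varepsilon$, and the oscillation of $E$ is at least $d-\varepsilon$. By (2.1), both integrals on the right of (2.3) are at most $\varepsilon$. This is a contradiction for small $\varepsilon$.

*Case $a\neq0$.* Choose successively:

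- a large $s_0$ with $E(s_0,r_*)>a-\varepsilon$;
- $r_0\in(-s_0,r_*)$ with $E(s_0,r_0)<a+\varepsilon$;
- $s_1>s_0$ with $E(s_1,r_0)=a+d$, which is possible because $E^R(r_0)\ge c$;
- $r_1\in(r_0,r_*)$ with $E(s_1,r_1)<a+\varepsilon$.

Now $a-\varepsilon\le E\le a+d$ on the rectangle, and the second form of Proposition 2 gives the same contradiction.

Thus $a=c$. For $r_*=+\infty$ this says that $E^L(+\infty)=E^R(+\infty)$. For finite $r_*$ it says that $E^R$ is left continuous. As a supremum of continuous functions, $E^R$ is lower semicontinuous. Since it is nonincreasing, it is also right continuous. Reflection gives the continuity of $E^L$. ∎

## 7. Proof of Theorem 1

By Dini's theorem, $E(s,\cdot)\to E^R$ locally uniformly. So every point where $E^R\neq0$ is interior to an interval $J=[r_0,r_1]$ such that, for some large $s_0$, Proposition 2 applies with fixed constants to all rectangles $[s_0,s_1]\times J$. We first prove convergence on such a strip.

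Translate $s$ so that $s_0=0$, and use the form (2.2). Constants may now depend on the solution and on $J$. Uniform convergence of $E$, together with (2.1) and (2.3), shows that $\|u(s)\|_{L^2(J)}$ converges and that

$$
\epsilon(s):=\sup_{r\in J}\|v(\cdot,r)\|_{L^2(s,\infty)}+\|uv\|_{L^2((s,\infty)\times J)}\longrightarrow0 .
$$

Put $\Phi=\int_0^sA\,ds'$ and $P=\partial_r\Phi=\int_0^sF\,ds'$. Then $P\approx s$. The function $|\partial_rP|=4\int_0^s|u|^2ds'$ is nondecreasing in $s$ and has $L^1(J)$ norm $\lesssim s$. Let a tilde denote multiplication by $e^{-i\Phi}$. Then

$$
\partial_s\tilde u=-im\tilde v+\tilde N_1,\qquad(\partial_r+iP)\tilde v=-im\tilde u+\tilde N_2 .\tag{7.1}
$$

Extend $\tilde u(s,\cdot)$ by zero outside $J$.

### Step 1: the frequency of $\tilde u(s)$ is $o(s)$

Write $f^h(r)=f(r+h)$ and $\Delta f=f^h-f$. We claim that for each fixed $a>0$,

$$
\sup_{|h|\le a/s}\|\Delta\tilde u(s)\|_{L^2(\mathbb R)}\longrightarrow0 .\tag{7.2}
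$$

In the interior of the strip, (7.1) gives

$$
\partial_s|\Delta\tilde u|^2+\partial_r|\Delta\tilde v|^2=2\operatorname{Re}\Big(\Delta\tilde N_1\,\overline{\Delta\tilde u}+\Delta\tilde N_2\,\overline{\Delta\tilde v}-i(\Delta P)\,\tilde v^h\,\overline{\Delta\tilde v}\Big).
$$

Multiply by a smooth cutoff $0\le\chi(r)\le1$ supported in the interior of $J$, and integrate over $[s_1,s]\times J$.

The term containing $\chi'$ is $O_\chi(\epsilon(s_1)^2)$. The term containing $\Delta P$ is

$$
\lesssim\|\chi\,\Delta P(s)\|_{L^1}\,\epsilon(s_1)^2\lesssim a\,\epsilon(s_1)^2 .
$$

The nonlinear terms are bounded pointwise by a constant times

$$
(|uv|+|u^hv^h|)(|u|+|u^h|)(|v|+|v^h|).
$$

Gronwall's inequality in $r$ gives $|v^h|\lesssim|v|+|h|^{1/2}$, and the same with $v$ and $v^h$ exchanged. So the product of the last two factors has $L^2$ norm $\lesssim\epsilon(s_1)+a^{1/2}$ on the region of integration. The first factor has $L^2$ norm $\lesssim\epsilon(s_1)$. Altogether,

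$$
\int\chi|\Delta\tilde u(s)|^2dr\le\|\Delta\tilde u(s_1)\|_2^2+C_{a,\chi}\,\epsilon(s_1).
$$

Let $s\to\infty$ and then $s_1\to\infty$. This proves (7.2) with the cutoff inserted. Since $E(s,\cdot)$ converges uniformly to a continuous function, the charge near the endpoints of $J$ is uniformly small. The cutoff can therefore be removed.

Now fix a small $\eta>0$. Let $f_s$ be the Fourier projection of $\tilde u(s)$ to the frequencies $|\xi|\le\eta s$. Averaging the square of (7.2) over $|h|\le2/(\eta s)$ and using Plancherel's theorem gives

$$
\|f_s-\tilde u(s)\|_{L^2(\mathbb R)}\longrightarrow0 .\tag{7.3}
$$

### Step 2: comparison with an approximate solution

Fix a large $s_1$. Put $f=f_{s_1}$, $k=\eta s_1$ and $D=-i\partial_r$. If $\eta$ is small, then $P\ge4k$ for $s\ge s_1$. For real $p\ge4k$ define

$$
G(p,\cdot)=(p+D)^{-1}f=\sum_{n\ge0}\frac{(-D)^nf}{p^{n+1}},\qquad f^\sharp=\sum_{n\ge0}\frac{|D^nf|}{(2k)^n}.
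$$

Bernstein's inequalities give $\|f^\sharp\|_2\lesssim1$ and $\|f^\sharp\|_\infty\lesssim k^{1/2}$. Moreover

$$
|G|\lesssim f^\sharp/p,\qquad|G-f/p|\lesssim kf^\sharp/p^2,\qquad|\partial_pG|\lesssim f^\sharp/p^2 .
$$

For $s\ge s_1$ set

$$
\vartheta=m^2\int_{s_1}^s\frac{ds'}{P},\qquad u^\flat=e^{i\vartheta}f,\qquad v^\flat=-me^{i\vartheta}G(P(s,r),r).
$$

The errors in the linear part of (7.1) are

$$
\begin{aligned}
R_1&:=\partial_su^\flat+imv^\flat=im^2e^{i\vartheta}(f/P-G),\\
R_2&:=(\partial_r+iP)v^\flat+imu^\flat=-me^{i\vartheta}\big(iG\,\partial_r\vartheta+\partial_pG\,\partial_rP\big).
\end{aligned}
$$

On $[s_1,\infty)\times J$ we have

$$
\|R_1\|_{L^1_sL^2_r}\lesssim\eta,\qquad\|v^\flat\|_{L^2_sL^\infty_r}\lesssim\eta^{1/2}.
$$

On the block $2^ns_1\le s\le2^{n+1}s_1$ we have $\|\sup_s|\partial_rP|\|_{L^1_r}\lesssim2^ns_1$ and $\|\sup_s|\partial_r\vartheta|\|_{L^1_r}\lesssim n+1$. Hence

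$$
\|R_2\|_{L^1_rL^2_s}\lesssim k^{1/2}\sum_{n\ge0}(n+1)(2^ns_1)^{-1/2}\lesssim\eta^{1/2}.
$$

Now integrate the identity

$$
\partial_s\big(\tilde u\,\overline{u^\flat}\big)+\partial_r\big(\tilde v\,\overline{v^\flat}\big)=\tilde N_1\overline{u^\flat}+\tilde N_2\overline{v^\flat}+\tilde u\,\overline{R_1}+\tilde v\,\overline{R_2}
$$

over $[s_1,s]\times J$. Recall that $u$ is bounded in $L^\infty_sL^2_r$ and $v$ in $L^\infty_rL^2_s$. So the last two terms and the fluxes through $r=r_0$ and $r=r_1$ are $O(\eta^{1/2})$. The nonlinear terms are

$$
\lesssim\|uv\|_{L^2}\big(\|vf\|_{L^2}+\|uv^\flat\|_{L^2}\big)\lesssim\epsilon(s_1).
$$

Therefore

$$
\sup_{s\ge s_1}\Big|\big\langle e^{-i\vartheta(s)}\tilde u(s)-\tilde u(s_1),\,f_{s_1}\big\rangle_{L^2(J)}\Big|\lesssim\eta^{1/2}+\epsilon(s_1).
$$

By (7.3) we may replace $f_{s_1}$ by $\tilde u(s_1)$, with an error tending to zero. Since $\|u(s)\|_{L^2(J)}$ converges, expanding the square gives

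$$
\limsup_{s_1\to\infty}\ \sup_{s\ge s_1}\big\|e^{-i\vartheta(s)}\tilde u(s)-\tilde u(s_1)\big\|_{L^2(J)}^2\lesssim\eta^{1/2}.
$$

The left side does not depend on $\eta$, so it vanishes. Thus

$$
\exp\Big(-im^2\int_1^s\frac{ds'}{P}\Big)\,\tilde u(s)\quad\text{converges in }L^2(J)\text{ as }s\to\infty.\tag{7.4}
$$

### Step 3: return to time slices

At a fixed time $t$, the coordinate $s$ ranges over an interval of length $|J|$ as $r$ ranges over $J$. By (7.1),

$$
\Big\|\sup_{s\le s'\le s+|J|}|\tilde u(s')-\tilde u(s)|\Big\|_{L^2(J)}\lesssim\epsilon(s).
$$

Over such an interval, the phase in (7.4) changes by $O(1/s)$. So (7.4) also holds along the slices of constant $t$.

Now undo the gauge change and the possible conjugation, and put $y=x-t=-2r$. Let $\varsigma=-\operatorname{sgn}E$ on the strip. Then $\varsigma P$ differs from $P_+$ by a bounded function of $r$ alone, so

$$
\frac{P_+}{1+P_+^2}-\frac{\varsigma}{P}=O(s^{-2}).
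$$

The gauge phase and $\varsigma\Phi$ add up to $\int_0^tA_+(t',y+t')\,dt'$, again up to a function of $r$ alone.

It follows that $e^{-iS_+(t,y)}u(t,y+t)$ converges in $L^2(-2J)$ to a function $U$. By (2.1),

$$
\int_{-2J}|U|^2dy=E^R(r_0)-E^R(r_1).\tag{7.5}
$$

### Step 4: all the charge is accounted for

We have defined $U$ on the open set $\{y:E^R(-y/2)\neq0\}$, with strong convergence on its compact subsets. Set $U=0$ elsewhere. The function $E^R$ is continuous and monotone, so (7.5) gives

$$
\|U\|_2^2=E_0(+\infty)-E^R(+\infty).
$$

By reflection, $e^{-iS_-(t,y)}v(t,y-t)$ converges in the same sense to a function $V$ with

$$
\|V\|_2^2=E^L(+\infty)-E_0(-\infty).
$$

Proposition 8 and the Gauss law now give

$$
\|U\|_2^2+\|V\|_2^2=E_0(+\infty)-E_0(-\infty)=\|\psi_0\|_2^2 .
$$

Given $\varepsilon>0$, choose compact sets on which the two convergences are strong and which carry all but $\varepsilon$ of $\|U\|_2^2+\|V\|_2^2$. By conservation of charge, the solution has charge at most $\varepsilon+o(1)$ outside the corresponding moving sets. Hence both convergences hold in $L^2(\mathbb R)$. This proves Theorem 1. ∎
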